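\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\p}{\partial}

\begin{document}
\begin{frontmatter}
\title{Type Jumping and K\"ahler Metrics with Small Poisson Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study where the type of a generalized K\"ahler structure, or the rank of a holomorphic Poisson structure, is forced to jump. On a compact K\"ahler Poisson manifold, we prove that every subvariety of codimension $k$ contains a point where the rank exceeds its global minimum by at most $2k$. This is sharp for every $k$. On a Fano manifold of any dimension it follows that the locus of rank at most $2k$ has dimension at least $k$; Bondal's conjecture predicts $2k+1$. The proof rests on an existence theorem for metrics: if the Poisson tensor has a zero, then every K\"ahler class contains metrics in which the tensor is uniformly as small as we wish. These metrics come from a deformation of the K\"ahler-Ricci flow.
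\end{abstract}
\end{frontmatter}

\section{Introduction}

Generalized complex geometry contains complex and symplectic geometry as extreme cases, and one manifold may display both, since the type of the structure can jump. In \cite{Wang}, Wang used generalized K\"ahler reduction to obtain generalized holomorphic line bundles over $\mathbb{C}P^2$. Two features of those examples are our starting point. The type jumps along a cubic curve, whichever deformation is chosen, and the deformation has to be scaled down until it is small with respect to the K\"ahler metric. One would like to know how much type jumping is unavoidable in higher dimensions, and whether smallness can be achieved by changing the metric within its class instead. We shall see that the answer to the second question gives an answer to the first.

By Hitchin's theorem \cite{Hi}, type jumping is governed by a holomorphic Poisson structure $\sigma$. The loci to be understood are therefore $D_{2k}=\{\rank\sigma\leq 2k\}$. Bondal \cite{Bo} conjectured that on a Fano manifold of dimension $n>2k$ the locus $D_{2k}$ has a component of dimension at least $2k+1$; see also \cite{Be}. Polishchuk \cite{Po} treated the first degeneracy locus by means of Bott's vanishing theorem. The conjecture was proved for $n=4$ by Gualtieri and Pym \cite{GP} and for $n=5$ by Druel, Pereira, Pym and Touzet \cite{DPPT3}, and further evidence is given in \cite{Aza}. For large $n$ the deeper loci are much harder to reach. Even the non-emptiness of $D_0$ when $h^{2,0}=0$ is stated as a conjecture in \cite{DPPT2}. It is verified there for projective manifolds with $n\leq 6$, for Fano manifolds with $n=7$, and for Fano manifolds with $n=8$ and $b_2=1$.

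Our main result (Thm.~\ref{main}) holds for any holomorphic Poisson structure on any compact connected K\"ahler manifold $M$. It says that every irreducible analytic subvariety $V\subset M$ satisfies
\begin{equation}\label{intro}
\min_V\,\rank\sigma\ \leq\ \min_M\,\rank\sigma+2\codim V.
\end{equation}
No relation between $V$ and $\sigma$ is assumed, and equality occurs in every codimension. Behind (\ref{intro}) is a vanishing theorem of Bott type: any product of $n-k$ classes of type $(1,1)$ vanishes on the open set where the rank exceeds its minimum by more than $2k$. On a Fano manifold we obtain $\dim D_{2k}\geq k$ for all $k\leq n$, and the same bound inside each Poisson subvariety of dimension at least $k$. The case $k=0$ is the existence of a zero. We do not prove Bondal's bound $2k+1$. The examples in \S~\ref{jump} show that it cannot be obtained by improving (\ref{intro}) in this generality.

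The source of these results is Thm.~\ref{small}. \emph{If $\sigma$ pairs to zero with all holomorphic $2$-forms, then every K\"ahler class contains metrics in which $\sigma$ is uniformly arbitrarily small.} To find such metrics we add to the potential of the K\"ahler-Ricci flow a function of $R\sigma$, with $R$ large. The function is borrowed from the hyperK\"ahler potentials of Calabi \cite{Cal} and Biquard-Gauduchon \cite{BG}. What matters here is that the resulting potential is concave in the metric and convex in the Poisson tensor. Along the flow we evolve a $\bar\p$-primitive of the $(0,2)$-form dual to $\sigma$. Evolving a $1$-form potential by a heat equation is an idea used by Streets for the pluriclosed flow \cite{St1,St2}. In our setting it is the Jacobi identity that produces the heat equation, and the maximum principle then bounds $\sigma$ by a multiple of $R^{-1/3}$.

The sections are arranged as follows. In \S~\ref{bas} we recall the relation between type and rank, and remove the part of $\sigma$ that holomorphic $2$-forms can detect. \S~\ref{alg} contains the linear algebra, and \S~\ref{flow} introduces the flow. The metrics are constructed in \S~\ref{met}. In \S~\ref{jump} we apply them to type-jumping loci and give examples. The estimates needed for the existence of the flow are collected in the appendix.

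\section{Basics of generalized geometry and Poisson structures}\label{bas}

Throughout, $M$ is a compact connected complex manifold of dimension $n$ which admits K\"ahler metrics. A holomorphic bivector field $\sigma=\frac12\sigma^{ij}\p_i\wedge\p_j$ is a \emph{Poisson structure} if it satisfies the Jacobi identity
\begin{equation}\label{jac}
\sigma^{ij}\p_i\sigma^{ac}+\sigma^{ia}\p_i\sigma^{cj}+\sigma^{ic}\p_i\sigma^{ja}=0.
\end{equation}
Repeated indices are summed. We also regard $\sigma$ as a map from the holomorphic cotangent bundle to the holomorphic tangent bundle, and we write $D_r=D_r(\sigma)$ for the analytic set where its rank is at most $r$. A \emph{Poisson subvariety} is a closed irreducible analytic subset $Y$ such that $\im\sigma(x)\subset T_xY$ at all smooth points $x$ of $Y$.

Given a K\"ahler form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, we denote by $\|\sigma\|_\omega$ the pointwise operator norm. This is the largest singular value of the matrix of $\sigma$ in a unitary frame. In a suitable unitary frame that matrix is a direct sum of skew $2\times2$ blocks and a zero block. Hence each non-zero singular value occurs at least twice.

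We recall how such tensors arise in generalized geometry; see \cite{Gu} for details. A generalized K\"ahler structure $(\mathbb{J}_1,\mathbb{J}_2)$ determines a Riemannian metric $g$ and two compatible complex structures $J_\pm$. The types of $\mathbb{J}_1$ and $\mathbb{J}_2$ are the complex dimensions of $\ker(J_+-J_-)$ and $\ker(J_++J_-)$, and the direct sum of these spaces is $\ker[J_+,J_-]$. By \cite{Hi}, $[J_+,J_-]g^{-1}$ is the real part of a Poisson structure $\sigma$ which is holomorphic with respect to $J_+$. Therefore
\begin{equation}\label{type}
\type\mathbb{J}_1+\type\mathbb{J}_2=n-\rank\sigma .
\end{equation}
Conversely, a Poisson structure on a compact K\"ahler manifold gives rise to generalized K\"ahler structures with $\mathbb{J}_2$ symplectic \cite{Go}.

\begin{definition}
A Poisson structure $\sigma$ on $M$ is called Hodge-trivial if $\sigma^{ij}\eta_{ij}=0$ for every holomorphic $2$-form $\eta$ on $M$.
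\end{definition}

The function $\sigma^{ij}\eta_{ij}$ is holomorphic, hence constant. So $\sigma$ is Hodge-trivial if it has a zero, and also if $h^{2,0}(M)=0$. The general case reduces to the Hodge-trivial one by the technique of subcalibrations, due to Frejlich-M\u{a}rcu\c{t} and used in \cite{DPPT1}. We include the short argument.

\begin{lemma}\label{split}
For any Poisson structure $\sigma$ on $M$ there are a Hodge-trivial Poisson structure $\sigma_0$ and an integer $\rho\geq0$ such that, at every point,
\[\im\sigma_0\subset\im\sigma,\qquad \rank\sigma=\rho+\rank\sigma_0 .\]
\end{lemma}
\begin{proof}
If $\sigma$ is not Hodge-trivial, there is a holomorphic $2$-form $\eta$ such that the endomorphism $\sigma\eta$ of $TM$ has non-zero trace. Its characteristic polynomial is constant on $M$. Let $e\neq0$ be the spectral projection onto the sum of the generalized eigenspaces with non-zero eigenvalues. Then $e$ has constant rank and $e=\sigma\eta\, q(\sigma\eta)$ for a fixed polynomial $q$.

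The tensor $B=\eta\, q(\sigma\eta)$ is skew-symmetric. It is thus a holomorphic $2$-form, and it is closed because $M$ is compact K\"ahler. Gauge transformations by closed $2$-forms preserve the Jacobi identity \cite{SW}, so
\[(1+s\sigma B)^{-1}\sigma=(1-e)\sigma+\frac{1}{1+s}\,e\sigma\]
is Poisson for all $s\neq-1$. Letting $s\to\infty$, we see that $\sigma'=(1-e)\sigma$ is Poisson. Since $e=\sigma B$, we have $\im\sigma=\im e\oplus\im\sigma'$. Now repeat the argument with $\sigma'$. The rank drops at each step, so the process stops.
\end{proof}

\section{A concave function of Hermitian metrics}\label{alg}

In this section $g=(g_{i\bar j})$ is a positive definite Hermitian $n\times n$ matrix and $\tau=(\tau^{ij})$ is a complex skew-symmetric matrix. For a positive definite Hermitian matrix $P=(P^{i\bar j})$, define $P_{k\bar l}$ by $P^{i\bar l}P_{k\bar l}=\delta^i_k$ and put
\[A_P^{i\bar j}=P^{i\bar j}+\tau^{ik}\,\overline{\tau^{jl}}\,P_{k\bar l}.\]
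The functions we need are
\begin{equation}\label{F}
F(g,\tau)=\inf_P\big\{A_P^{i\bar j}g_{i\bar j}-\log\det P\big\}-n,\qquad \Psi=F-\log\det g .
\end{equation}
The function $\Psi$ is unchanged by a change of basis, when $g$ and $\tau$ are transformed as tensors. Subscripts $g,\tau,\bar\tau$ will denote partial derivatives. Derivatives in $g$ are extended complex linearly from Hermitian matrices to all matrices.

\begin{lemma}\label{prop}
The infimum in (\ref{F}) is attained at a unique $P$. The function $F$ is smooth, concave in $g$ and convex in $\tau$, and $\p F/\p g_{i\bar j}=A^{i\bar j}$, where $A=A_P$. At $g=1$ the following hold.

(i) $A=(1+4\tau\tau^*)^{1/2}$ and $P=\frac12(1+A)$.

(ii) If $\lambda$ is the largest singular value of $\tau$, then
\[\max\{0,2\lambda-1\}\leq\Psi\leq 2n\lambda .\]

(iii) $F_\tau(\dot\tau)=K_{ac}\dot\tau^{ac}$ for a skew-symmetric matrix $K$ which satisfies
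\[2\tau^{ic}K_{mc}=A^{i\bar m}-\delta^{im}.\]
\end{lemma}
\begin{proof}
$F$ is concave in $g$ because it is an infimum of affine functions. After a change of basis, which can be chosen to depend smoothly on $g$, we may take $g=1$. The expression to be minimized becomes
\begin{equation}\label{obj}
\tr P+\tr(\tau^*P^{-1}\tau)-\log\det P .
\end{equation}
Its middle term equals $\sup_B\{2\,\mathrm{Re}\tr(B^*\tau)-\tr(B^*PB)\}$. Hence (\ref{obj}) is jointly convex in $(\tau,P)$, and its infimum over $P$ is convex in $\tau$.

The expression (\ref{obj}) is strictly convex in $P$. Its critical point equation is $P^2-P=S$, where $S=\tau\tau^*$, and the positive solution is $P=\frac12(1+(1+4S)^{1/2})$. This gives existence, uniqueness and smoothness. Since $P$ is a critical point, first derivatives of $F$ can be computed with $P$ held fixed. In particular $\p F/\p g_{i\bar j}=A^{i\bar j}$.

Skew-symmetry gives $S^T=\tau^*\tau$, so $\tau S^T=S\tau$ and $\tau(P^{-1})^T=P^{-1}\tau$. Therefore
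\[A=P+\tau(P^{-1})^T\tau^*=P+P^{-1}S=2P-1,\]
which proves (i).

Let $\lambda_1,\dots,\lambda_n$ be the singular values of $\tau$ and $w_i=(1+4\lambda_i^2)^{1/2}$. Then
\[\Psi=\sum_i\Big(w_i-1-\log\frac{1+w_i}{2}\Big).\]
The $i$-th summand lies between $\frac12(w_i-1)$ and $w_i-1$, and $\max\{1,2\lambda_i\}\leq w_i\leq1+2\lambda_i$. If $\lambda>0$, it occurs at least twice among the $\lambda_i$. This proves (ii).

Finally $F_\tau(\dot\tau)=\tr(\tau^*P^{-1}\dot\tau)$, so we may take $K=\overline{P^{-1}\tau}$. This matrix is skew-symmetric because $\tau(P^{-1})^T=P^{-1}\tau$. Moreover $\tau K^T=SP^{-1}=P-1=\frac12(A-1)$, which is (iii).
\end{proof}

The two convexity properties combine to control the mixed second derivatives.

\begin{lemma}\label{mixed}
At $g=1$, for every complex matrix $N=(N_{i\bar m})$ and every skew-symmetric $\dot\tau$,
\[2\,\mathrm{Re}\,F_{g\bar\tau}(N,\overline{\dot\tau})\ \leq\ F_{\tau\bar\tau}(\dot\tau,\overline{\dot\tau})+A^{i\bar j}N_{i\bar m}\overline{N_{j\bar m}} .\]
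\end{lemma}
\begin{proof}
For small $z\in\mathbb{C}$ let $a=1+zN$. By the invariance of $\Psi$,
\[F(aa^*,\tau-z\dot\tau)=\log|\det a|^2+\Psi\big(1,a^T(\tau-z\dot\tau)a\big).\]
The first term on the right is harmonic in $z$. The second is a convex function composed with a holomorphic map, so it is subharmonic. Applying $\p_z\p_{\bar z}$ to the left side at $z=0$, we get
\[A^{i\bar j}(NN^*)_{i\bar j}+F_{gg}(N,N^*)-2\,\mathrm{Re}\,F_{g\bar\tau}(N,\overline{\dot\tau})+F_{\tau\bar\tau}(\dot\tau,\overline{\dot\tau})\geq0 .\]
Write $N=N_1+\sqrt{-1}N_2$ with $N_1,N_2$ Hermitian. By concavity,
\[F_{gg}(N,N^*)=F_{gg}(N_1,N_1)+F_{gg}(N_2,N_2)\leq0,\]
and the inequality follows.
\end{proof}

\section{A deformation of the K\"ahler-Ricci flow}\label{flow}

Fix a Poisson structure $\sigma$, a K\"ahler class $\alpha$ and a K\"ahler form $\hat\omega\in\alpha$, with Ricci form $\Ric(\hat\omega)=-\sqrt{-1}\p\bar\p\log\det\hat g$. Choose $t_0>0$ so small that
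\[\hat\omega_t:=\hat\omega+(t_0-t)\Ric(\hat\omega)\]
satisfies $\frac12\hat\omega\leq\hat\omega_t\leq2\hat\omega$ for $0\leq t\leq t_0$. Given $R>0$, put $\tau=R\sigma$ and consider the equation
\begin{equation}\label{eq}
\p_t\varphi=\log\frac{\omega^n}{\hat\omega^n}+\Psi(g,\tau),\qquad \omega=\hat\omega_t+\sqrt{-1}\p\bar\p\varphi>0,\qquad \varphi(0)=0,
\end{equation}
where $g$ is the metric of $\omega$. Neither $t_0$ nor the initial metric $\hat\omega_0$ depends on $R$, and $\omega(t_0)$ lies in $\alpha$.

In a holomorphic chart, write $F$ for the local function $F(g,\tau)=\log\det g+\Psi$. Then (\ref{eq}) gives
\begin{equation}\label{geq}
\p_tg_{k\bar l}=\p_k\p_{\bar l}F .
\end{equation}
By Lemma~\ref{prop}, the equation (\ref{eq}) is parabolic, with linearization
\[\Box=\p_t-A^{i\bar j}\p_i\p_{\bar j}.\]
Here $A$ is a globally defined tensor and $A\geq g^{-1}$. We apply $\Box$ to functions, including the components of tensors in a chart. By \emph{normal coordinates at $(x,t)$} we mean time-independent holomorphic coordinates in which, at $(x,t)$, we have $g_{i\bar j}=\delta_{ij}$ and all first spatial derivatives of $g_{i\bar j}$ vanish.

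\begin{lemma}\label{evol}
At the centre of normal coordinates,
\[\Box g_{k\bar l}=H_{k\bar l}:=F_{\tau\bar\tau}(\p_k\tau,\overline{\p_l\tau}),\]
and $H$ is positive semi-definite. Moreover $\Box\Psi\leq0$.
\end{lemma}
\begin{proof}
Since $\tau$ is holomorphic and the first derivatives of $g$ vanish, (\ref{geq}) reads $\p_tg_{k\bar l}=A^{i\bar j}\p_k\p_{\bar l}g_{i\bar j}+H_{k\bar l}$. The K\"ahler condition gives $\p_k\p_{\bar l}g_{i\bar j}=\p_i\p_{\bar j}g_{k\bar l}$, which proves the formula. Convexity of $F$ in $\tau$ gives $H\geq0$.

It follows that $\Box\log\det g=\tr H$ at the centre. On the other hand $\p_tF=A^{i\bar j}\p_tg_{i\bar j}$, so $\Box F=0$ by (\ref{geq}). Thus $\Box\Psi=-\tr H\leq0$.
\end{proof}

In particular $\Psi$ stays bounded, and for fixed $R$ the flow can be treated much like the K\"ahler-Ricci flow.

\begin{proposition}\label{exist}
For every $R>0$, the equation (\ref{eq}) has a smooth solution on $M\times[0,t_0]$.
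\end{proposition}

The proof is given in the appendix.

\section{K\"ahler metrics with small Poisson tensor}\label{met}

Lowering the indices of $\sigma$ with a K\"ahler metric gives a $(0,2)$-form $b$, with components
\[b_{\bar k\bar l}=\sigma^{ij}g_{i\bar k}g_{j\bar l}.\]
For a $(0,1)$-form $\xi$, the equation $\bar\p\xi=b$ means $\p_{\bar k}\xi_{\bar l}-\p_{\bar l}\xi_{\bar k}=b_{\bar k\bar l}$.

\begin{lemma}\label{exact}
If $\sigma$ is Hodge-trivial, then $b$ is $\bar\p$-exact for every K\"ahler metric.
\end{lemma}
\begin{proof}
In normal coordinates one sees that $\bar\p b=0$. The harmonic $(0,2)$-forms are the conjugates $\bar\eta$ of holomorphic $2$-forms. The pointwise inner product of $b$ and $\bar\eta$ is a constant multiple of $\sigma^{ij}\eta_{ij}=0$. So the harmonic part of $b$ vanishes.
\end{proof}

From now on $g$ is the solution given by Prop.~\ref{exist}. Contracting $\p b$ with $A$ defines a global $(0,1)$-form $\beta$, with components $\beta_{\bar l}=A^{i\bar m}\p_ib_{\bar m\bar l}$. The next lemma is the only step in the construction that uses the Jacobi identity.

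\begin{lemma}\label{bflow}
Along the flow, $\p_tb=\bar\p\beta$.
\end{lemma}
\begin{proof}
Consider the vector field
\[X^j=\p_i\sigma^{ij}+\sigma^{ij}\p_iF=\nabla_i\sigma^{ij}+\sigma^{ij}\p_i\Psi,\]
where $\nabla$ is the Levi-Civita connection. The second expression shows that $X$ is globally defined. The first, together with (\ref{geq}), gives $\p_{\bar k}X^j=\sigma^{ij}\p_tg_{i\bar k}$. Since $\p_{\bar k}g_{j\bar l}$ is symmetric in $k$ and $l$,
\[\p_{\bar k}(X^jg_{j\bar l})-\p_{\bar l}(X^jg_{j\bar k})=\sigma^{ij}\big(\p_tg_{i\bar k}\,g_{j\bar l}+g_{i\bar k}\,\p_tg_{j\bar l}\big)=\p_tb_{\bar k\bar l}.\]

It remains to check that $X^jg_{j\bar l}=\beta_{\bar l}$. At the centre of normal coordinates, Lemma~\ref{prop}(iii) and (\ref{jac}) give
\begin{align*}
\sigma^{ij}\p_i\Psi&=K_{ac}\,\sigma^{ij}\p_i\tau^{ac}
=-K_{ac}\big(\tau^{ia}\p_i\sigma^{cj}+\tau^{ic}\p_i\sigma^{ja}\big)\\
&=2\tau^{ic}K_{mc}\,\p_i\sigma^{mj}=(A^{i\bar m}-\delta^{im})\,\p_i\sigma^{mj}.
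\end{align*}
Hence $X^j=A^{i\bar m}\p_i\sigma^{mj}=A^{i\bar m}\p_ib_{\bar m\bar j}$ at that point.
\end{proof}

\begin{lemma}\label{xi}
Suppose that $\bar\p\xi_0=b(0)$. Then there is a smooth family of $(0,1)$-forms $\xi(t)$, $0\leq t\leq t_0$, with $\xi(0)=\xi_0$, such that in every holomorphic chart
\begin{equation}\label{xieq}
\bar\p\xi=b,\qquad \Box\xi_{\bar l}=(\p_{\bar l}A^{i\bar m})\,\p_i\xi_{\bar m}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\xi'(t)=\xi_0+\int_0^t\beta\,ds$. Then $\bar\p\xi'=b$ by Lemma~\ref{bflow}. Solve the linear parabolic equation $\Box h=A^{i\bar m}\p_i\xi'_{\bar m}$, $h(0)=0$, for a complex function $h$ on $M\times[0,t_0]$, and put $\xi=\xi'+\bar\p h$. Then $\bar\p\xi=b$ and $\p_th=A^{i\bar m}\p_i\xi_{\bar m}$. Therefore
\[\p_t\xi_{\bar l}=A^{i\bar m}\p_i(\p_{\bar m}\xi_{\bar l}-\p_{\bar l}\xi_{\bar m})+\p_{\bar l}(A^{i\bar m}\p_i\xi_{\bar m}).\]
Expanding the last term gives (\ref{xieq}).
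\end{proof}

\begin{proposition}\label{boch}
The function $|\xi|^2=g^{k\bar l}\,\overline{\xi_{\bar k}}\,\xi_{\bar l}$ satisfies
\[\Box|\xi|^2\leq-R\,\|\sigma\|_\omega^3 .\]
\end{proposition}
\begin{proof}
We compute at the centre of normal coordinates. Put $N_{i\bar m}=\p_i\xi_{\bar m}$ and $\dot\tau=\xi_{\bar l}\,\p_l\tau$. By Lemma~\ref{evol} we have $\Box g^{k\bar l}=-H_{l\bar k}$, so
\[(\Box g^{k\bar l})\,\overline{\xi_{\bar k}}\,\xi_{\bar l}=-F_{\tau\bar\tau}(\dot\tau,\overline{\dot\tau}).\]
Recall that $A=F_g$, and that $\p_{\bar l}g$ and $\p_{\bar l}\tau$ vanish at the centre. Hence (\ref{xieq}) gives
\[\overline{\xi_{\bar l}}\;\Box\xi_{\bar l}=F_{g\bar\tau}(N,\overline{\dot\tau}).\]
The product rule now yields
\begin{align*}
\Box|\xi|^2={}&-F_{\tau\bar\tau}(\dot\tau,\overline{\dot\tau})+2\,\mathrm{Re}\,F_{g\bar\tau}(N,\overline{\dot\tau})-A^{i\bar j}N_{i\bar m}\overline{N_{j\bar m}}\\
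&-A^{i\bar j}\,\p_{\bar j}\xi_{\bar m}\,\overline{\p_{\bar i}\xi_{\bar m}} .
\end{align*}
The first line on the right is non-positive by Lemma~\ref{mixed}.

To estimate the second line we may assume that $\sigma\neq0$ at the point. Rotate the coordinates so that $\sigma$ is block diagonal there and $|\sigma^{12}|=\|\sigma\|_\omega$. By Lemma~\ref{prop}(i), $A$ is diagonal and $A^{1\bar1}=A^{2\bar2}\geq2R\|\sigma\|_\omega$. Since $\p_{\bar1}\xi_{\bar2}-\p_{\bar2}\xi_{\bar1}=\sigma^{12}$, we obtain
\[A^{i\bar j}\,\p_{\bar j}\xi_{\bar m}\,\overline{\p_{\bar i}\xi_{\bar m}}\geq2R\|\sigma\|_\omega\big(|\p_{\bar1}\xi_{\bar2}|^2+|\p_{\bar2}\xi_{\bar1}|^2\big)\geq R\|\sigma\|_\omega^3 .\qedhere\]
\end{proof}

\begin{theorem}\label{small}
Let $\sigma$ be a Hodge-trivial Poisson structure on a compact K\"ahler manifold $M$. For every K\"ahler class $\alpha$ and every $\varepsilon>0$ there is a K\"ahler form $\omega\in\alpha$ such that $\|\sigma\|_\omega\leq\varepsilon$ everywhere on $M$.
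\end{theorem}
\begin{proof}
By Lemma~\ref{exact} we can choose $\xi_0$ with $\bar\p\xi_0=b(0)$. The number $Q=\sup_M|\xi_0|^2$, computed with $\hat\omega_0$, does not depend on $R$. Run the flow with parameter $R$, let $\xi$ be given by Lemma~\ref{xi}, and consider
\[Z=t\,\Psi^3+(2n)^3R^2|\xi|^2 .\]
Since $\Psi\geq0$ and $\Box\Psi\leq0$, we have $\Box(\Psi^3)\leq0$. By Prop.~\ref{boch} and the upper bound in Lemma~\ref{prop}(ii),
\[\Box Z\leq\Psi^3-\big(2nR\|\sigma\|_\omega\big)^3\leq0 .\]
The maximum principle gives $t_0\Psi^3\leq(2n)^3R^2Q$ at time $t_0$. The lower bound in Lemma~\ref{prop}(ii) then shows that $\omega=\omega(t_0)\in\alpha$ satisfies
\[\|\sigma\|_\omega\leq\frac{1}{2R}+n\Big(\frac{Q}{t_0R}\Big)^{1/3}.\]
This is at most $\varepsilon$ when $R$ is large.
\end{proof}

\section{Type-jumping loci from small Poisson tensors}\label{jump}

Where $\sigma$ has large rank, the metrics of Thm.~\ref{small} must have many small eigenvalues. Their high exterior powers therefore accumulate on the degeneracy loci. In the following, $[Y]$ denotes the current of integration over $Y$ or its cohomology class.

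\begin{proposition}\label{current}
Let $\sigma$ be Hodge-trivial, let $Y$ be a Poisson subvariety of dimension $d$, and let $0\leq k\leq d$. For every K\"ahler class $\alpha$, the class $\alpha^{d-k}\cup[Y]$ is represented by a non-zero closed positive current of bidimension $(k,k)$ supported in $Y\cap D_{2k}$.
\end{proposition}
\begin{proof}
Fix $\hat\omega\in\alpha$, and let $\omega_\varepsilon\in\alpha$ be K\"ahler forms with $\|\sigma\|_{\omega_\varepsilon}\leq\varepsilon$. The closed positive currents $\omega_\varepsilon^{d-k}\wedge[Y]$ lie in the required class. They all have mass $\int_Y\hat\omega^d>0$ with respect to $\hat\omega$. Along a sequence $\varepsilon\to0$ they converge weakly to a closed positive current with the same class and mass, supported in $Y$. It suffices to show that their mass on any compact set $E\subset M\setminus D_{2k}$ tends to zero. Below, $c$ and $C$ are positive constants depending on $E$, $\sigma$ and $\hat\omega$, but not on $\varepsilon$.

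Let $x\in E$ be a smooth point of $Y$. Then $\sigma(x)\in\wedge^2T_xY$ has rank at least $2k+2$. Choose an $\hat\omega$-unitary basis of $T_xY$ which diagonalizes $\omega_\varepsilon$, with eigenvalues $\mu_1\leq\dots\leq\mu_d$. The $\hat\omega$-norm of the exterior power $\sigma^{k+1}$ has a positive lower bound on $E$. Its components are sums of a bounded number of products
\[\pm\,\sigma^{a_1b_1}\cdots\sigma^{a_{k+1}b_{k+1}}\]
with distinct indices. So one such product is bounded below in modulus. All entries of $\sigma$ are bounded above, so each factor of this product has modulus at least $c$. One of its $k+1$ disjoint pairs of indices, say $(a,b)$, avoids $\{1,\dots,k\}$. Hence
\[c\,\mu_{k+1}\leq|\sigma^{ab}|\sqrt{\mu_a\mu_b}\leq\|\sigma\|_{\omega_\varepsilon}\leq\varepsilon .\]
As volume forms on $T_xY$, we therefore have
\[\omega_\varepsilon^{d-k}\wedge\hat\omega^k\leq\mu_{k+1}\mu_{k+2}\cdots\mu_d\,\hat\omega^d\leq C\varepsilon\,\omega_\varepsilon^{d-k-1}\wedge\hat\omega^{k+1}.\]
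The integral of the last expression over all of $Y$ is $C\varepsilon\int_Y\hat\omega^d$, which tends to zero.
\end{proof}

\noindent\emph{Remark}. Taking $Y=M$ and $k=0$, we see that a Hodge-trivial Poisson structure has a zero. The proof used only the metrics $\omega_\varepsilon$. So if one K\"ahler class contains such metrics, then $\sigma$ has a zero and is Hodge-trivial. The hypothesis of Thm.~\ref{small} is thus necessary. The analogous criterion for zeros of holomorphic vector fields, in terms of holomorphic $1$-forms, is due to Carrell and Lieberman \cite{CL}.

\begin{theorem}\label{main}
Let $\sigma$ be any holomorphic Poisson structure on a compact connected K\"ahler manifold $M$ of dimension $n$, and let $\rho$ be its minimal rank. For $0\leq k\leq n$ the following hold.

(i) Any product of $n-k$ classes in $H^{1,1}(M,\mathbb{R})$ restricts to zero in the cohomology of $M\setminus D_{\rho+2k}$.

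(ii) $D_{\rho+2k}$ meets every non-empty closed irreducible analytic subset of codimension at most $k$.

(iii) The restriction $H^i(M,\mathbb{R})\to H^i(D_{\rho+2k},\mathbb{R})$ is injective for $i\leq k$.

(iv) $\dim(Y\cap D_{\rho+2k})\geq k$ for every Poisson subvariety $Y$ of dimension at least $k$.
\end{theorem}
\begin{proof}
Let $\sigma_0$ be given by Lemma~\ref{split}. It has a zero by the remark, so the integer in that lemma is the minimal rank $\rho$. Hence $D_{\rho+2k}(\sigma)=D_{2k}(\sigma_0)$; call this set $D$. Poisson subvarieties of $\sigma$ are Poisson subvarieties of $\sigma_0$, and we apply Prop.~\ref{current} to $\sigma_0$.

For a K\"ahler class $\alpha$, we obtain a closed current $T$ which represents $\alpha^{n-k}$ and is supported in $D$. Currents compute de Rham cohomology, so $\alpha^{n-k}$ restricts to zero on $M\setminus D$. The K\"ahler cone is open in $H^{1,1}(M,\mathbb{R})$, and (i) follows by polarization.

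If an irreducible analytic subset $V$ of dimension $m\geq n-k$ were disjoint from $D$, then (i) would give $\int_V\alpha^m=0$. This is impossible, which proves (ii).

Suppose that $x\in H^i(M,\mathbb{R})$ restricts to zero on $D$. A compact analytic set is a deformation retract of a neighbourhood, so $x$ has a representative which vanishes near $D$. Its product with $T$ is zero, whence $x\cup\alpha^{n-k}=0$. If $i\leq k$, then $x\cup\alpha^{n-i}=0$, and $x=0$ by the hard Lefschetz theorem. This proves (iii).

Finally, a closed positive current of bidimension $(k,k)$ which is supported in an analytic set of dimension less than $k$ is zero \cite[Ch.~III, \S~2]{De}. So (iv) follows from Prop.~\ref{current}.
\end{proof}

\begin{corollary}
Suppose that $h^{2,0}(M)=0$, as is the case when $M$ is Fano or rationally connected. Then, for every Poisson structure and every $0\leq k\leq n$, the locus $D_{2k}$ has dimension at least $k$ and meets every subvariety of codimension $k$.
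\end{corollary}
\begin{proof}
Every Poisson structure on $M$ is Hodge-trivial, so $\rho=0$.
\end{proof}

By (\ref{type}), the theorem has the following form in generalized geometry.

\begin{corollary}
Let $(M,\mathbb{J}_1,\mathbb{J}_2)$ be a compact connected generalized K\"ahler manifold of real dimension $2n$ such that $(M,J_+)$ admits a K\"ahler metric. Let $m$ be the maximum of $\type\mathbb{J}_1+\type\mathbb{J}_2$. For $0\leq k\leq n$, the locus
\[\{\type\mathbb{J}_1+\type\mathbb{J}_2\geq m-2k\}\]
has complex dimension at least $k$ and meets every $J_+$-subvariety of codimension $k$. If $h^{2,0}(M,J_+)=0$, then $m=n$.
\end{corollary}

We finish with three examples.

\textbf{The projective plane.} For a non-zero $\sigma$ on $\mathbb{C}P^2$, Thm.~\ref{small} can be checked directly. In dimension two we have $\|\sigma\|^2_\omega=\|\sigma\|^2_{\hat\omega}\,\omega^2/\hat\omega^2$. By Yau's theorem \cite{Yau}, for each $\delta>0$ there are $\omega\in[\hat\omega]$ and a constant $c_\delta$ with
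\[\omega^2=\frac{c_\delta\,\hat\omega^2}{\|\sigma\|_{\hat\omega}^2+\delta}.\]
Then $\|\sigma\|_\omega^2\leq c_\delta$. Since $\sigma$ vanishes on a cubic, $\|\sigma\|_{\hat\omega}^{-2}$ is not integrable, and $c_\delta\to0$ as $\delta\to0$. The volume accumulates on the cubic, which is the type-jumping locus. In higher dimensions the volume form no longer determines $\|\sigma\|_\omega$, and the flow (\ref{eq}) takes the place of this equation.

\textbf{Sharpness.} Let $C$ be an elliptic curve with flat coordinate $w$, and give $M=(\mathbb{C}P^1\times C)^k$ the Poisson structure $\sum_{i=1}^kz_i\p_{z_i}\wedge\p_{w_i}$. Its minimal rank is $0$. The submanifold $\{z_1=\dots=z_k=1\}$ has codimension $k$, and the rank is $2k$ at each of its points. So equality holds in (\ref{intro}). For a rational example, replace $\mathbb{C}P^1\times C$ by a rational elliptic surface whose Poisson structure vanishes on one fibre, and take a product of other fibres. Using $k+1$ factors, we see that neither (i) nor (ii) of Thm.~\ref{main} can be improved by one.

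\textbf{The role of the Jacobi identity.} Let $n\geq7$ and $x\in\mathbb{C}P^n$. The bundle $\wedge^2T\mathbb{C}P^n\otimes\mathcal{O}(-1)$ is globally generated, so the bivector fields vanishing at $x$ generate $\wedge^2T\mathbb{C}P^n$ away from $x$. Skew-symmetric matrices of rank at most $2$ have codimension $\binom{n-2}{2}>n$. Hence a general bivector field vanishing at $x$ has rank at least $4$ at all other points. A hyperplane not containing $x$ then violates (\ref{intro}).

\section{Appendix}

Here we prove Prop.~\ref{exist}, following the usual scheme for the K\"ahler-Ricci flow \cite{TZ}. The equation is parabolic, so it has a solution for a short time. It suffices to show that a solution on $[0,t_1)$, with $t_1\leq t_0$, has all derivatives bounded and has $\omega$ uniformly equivalent to $\hat\omega$. The constants $C$ below may depend on $R$ but not on $t$. We write $\dot\varphi=\p_t\varphi$, and $\tr_A\chi=A^{i\bar j}\chi_{i\bar j}$ for a real $(1,1)$-form $\chi=\sqrt{-1}\chi_{i\bar j}dz^i\wedge d\bar z^j$.

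\textbf{The potential.} Lemma~\ref{evol} and the maximum principle give $0\leq\Psi\leq C$. By Lemma~\ref{prop},
\begin{equation}\label{AP}
g^{-1}\leq P\leq A\leq Cg^{-1}.
\end{equation}
At a spatial maximum of $\varphi$ we have $\omega\leq2\hat\omega$, so $\dot\varphi\leq C$ there. At a spatial minimum $\omega\geq\frac12\hat\omega$, so $\dot\varphi\geq-C$ there. Hence $|\varphi|\leq C$. We also record that
\begin{equation}\label{boxphi}
\Box\varphi=\dot\varphi-\tr_A\omega+\tr_A\hat\omega_t\geq\dot\varphi-C+\tfrac12\tr_A\hat\omega .
\end{equation}

\textbf{The metric.} Let $C_0\geq0$ bound the Ricci and bisectional curvatures of $\hat\omega$ in absolute value. Differentiating (\ref{eq}) in time gives
\begin{equation}\label{boxdot}
\Box\dot\varphi=-\tr_A\Ric(\hat\omega)\leq C_0\tr_A\hat\omega .
\end{equation}
Let $u=g^{k\bar l}\hat g_{k\bar l}$. We claim that the Chern-Lu inequality holds in the form
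\begin{equation}\label{CL}
\Box\log u\leq C_0\tr_A\hat\omega .
\end{equation}
Take normal coordinates in which $A$ is diagonal at the centre. Let $\hat\nabla$ and $\hat R$ be the connection and curvature of $\hat g$. By Lemma~\ref{evol},
\begin{align*}
\Box u&=-H_{l\bar k}\hat g_{k\bar l}-\sum_{i,k}A^{i\bar i}\p_i\p_{\bar i}\hat g_{k\bar k}
\leq\sum_{i,k}A^{i\bar i}\big(\hat R_{i\bar ik\bar k}-|\hat\nabla_i\p_k|_{\hat g}^2\big)\\
&\leq C_0\,u\tr_A\hat\omega-\sum_{i,k}A^{i\bar i}|\hat\nabla_i\p_k|_{\hat g}^2 .
\end{align*}
Moreover $\p_iu=\sum_k\hat g(\hat\nabla_i\p_k,\p_{\bar k})$, so $|\p_iu|^2\leq u\sum_k|\hat\nabla_i\p_k|^2_{\hat g}$. Since
\[\Box\log u=u^{-1}\Box u+u^{-2}\sum_iA^{i\bar i}|\p_iu|^2,\]
the claim follows.

Put $B=2C_0+2$. Combining (\ref{boxphi}), (\ref{boxdot}) and (\ref{CL}) with $\tr_A\hat\omega\geq u$, we find
\[\Box(\dot\varphi-B\varphi)\leq C-B\dot\varphi,\qquad \Box(\log u-B\varphi)\leq C-B\dot\varphi-u .\]
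Since $\varphi$ is bounded, the first inequality and the maximum principle give $\dot\varphi\leq C$. As $\Psi\geq0$, this means $\omega^n\leq C\hat\omega^n$. We also have $-\dot\varphi\leq\log(\hat\omega^n/\omega^n)\leq n\log u$. So at a maximum of $\log u-B\varphi$ with $t>0$ we get $u\leq C+Bn\log u$, which bounds $u$ at that point and hence everywhere. The bounds on $u$ and on $\omega^n/\hat\omega^n$ together give
\[C^{-1}\hat\omega\leq\omega\leq C\hat\omega .\]

\textbf{Higher derivatives.} By the last inequality and (\ref{AP}), on a fixed coordinate ball the minimizer $P$ stays in a compact set $\mathcal{P}$ of positive definite matrices. Thus $\varphi$ solves the Bellman equation
\[\p_t\varphi=\min_{P\in\mathcal{P}}\big\{A_P^{i\bar j}\,\p_i\p_{\bar j}\varphi+f_P\big\},\]
where $f_P=\tr_{A_P}\hat\omega_t-\log\det P-\log\det\hat g-n$. The real operators $A_P^{i\bar j}\p_i\p_{\bar j}$ are uniformly elliptic. Their coefficients and the functions $f_P$ are smooth in space and time, uniformly in $P\in\mathcal{P}$. For such an equation, the Evans-Krylov theorem \cite{Kr,LW} bounds the interior parabolic $C^{2,\gamma}$ norm of a solution, for some $\gamma>0$, in terms of these data and $\sup|\varphi|$. Since $F$ is smooth, we may then differentiate (\ref{eq}) and apply the Schauder estimates repeatedly. All derivatives of $\varphi$ are therefore bounded on $M\times[t_1/2,t_1)$. The solution extends smoothly to $t_1$, and beyond $t_1$ if $t_1<t_0$. This proves Prop.~\ref{exist}.

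\end{document}
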